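\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\KL}[2]{D\bigl(#1\,\big\|\,#2\bigr)}

\begin{document}

\title{Upper tails for random hypergraphs at all polynomial densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

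\begin{abstract}
Let $X_H$ be the number of copies of a fixed $r$-uniform hypergraph $H$ in the random hypergraph $G_{n,p}^{(r)}$. Liu and Zhao found the first order asymptotics of $\log \PP(X_H\ge(1+\delta)\EE X_H)$ for cliques and for one other hypergraph, when $p$ decays like a small power of $n$.

We treat every $H$, and every $p\to0$ that exceeds the appearance threshold of $H$ by an arbitrarily small power of $n$. To any prescribed accuracy, the rate is the value of an explicit optimization problem whose number of variables does not depend on $n$ or $p$. The problem combines planting with a tilting of links, in which edges are not independent. Without the bound on the number of variables, the formula holds down to a polylogarithmic factor above the threshold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The upper tail problem in random graphs}

How unlikely is it that $G_{n,p}$ contains $1+\delta$ times the expected number of copies of a fixed graph $H$? This is the ``infamous'' question of Janson and Ruci\'nski \cite{JR}. The logarithm of the probability was found up to a factor $\log(1/p)$ in \cite{JOR}. Work on the leading constant has two parts:
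\begin{enumerate}
\item[(1)] expressing the rate as the value of a variational problem of high dimension;
\item[(2)] reducing that problem to a few parameters.
\end{enumerate}
For (1), the usual choice is the mean-field problem, which asks for the cheapest way to reach the required count with independent edges \cite{CV,CD,Eld}. Write $\Delta$ for the maximum degree of $H$. Part (2) was carried out for $n^{-1/\Delta}\ll p\ll1$ in \cite{LuZ,BGLZ}, and the resulting formula for the rate is known in that range for connected $H$ \cite{HMS,BB,BK}.

Copies of $H$ already appear at the much smaller density $n^{-1/m(H)}$, where
\[
m(H)=\max_{\emptyset\ne J\subseteq H}\frac{|E(J)|}{|V(J)|}.
\]
Connected regular graphs are understood in this sparser regime as well \cite{HMS,BB}. For irregular graphs, Cohen Antonir, Harel, Mousset and Samotij \cite{CHMS} recently showed that the mean-field problem can give the wrong answer below $n^{-1/\Delta}$. They corrected it by an entropy term, and proved the corrected formula for connected irregular $H$ and $p\ge\max\{n^{-1/m(H)},n^{-1/\Delta-\eps_H}\}(\log n)^{\omega(1)}$, where $\eps_H>0$ is explicit.

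\subsection{Random hypergraphs}

From now on $H$ is an $r$-uniform hypergraph (an \emph{$r$-graph}), $r\ge2$, with at least one edge and no isolated vertices. Let $X_H$ count its copies in the binomial random $r$-graph $G^{(r)}_{n,p}$. The problem was studied in this setting by Liu and Zhao, whose main theorem gives the rate for one $3$-graph on six vertices and for cliques.

\begin{theorem}[{\cite[Theorem 1.2(a)]{LiZ}}]
Let $H=K_k^{(r)}$ with $k>r$, and fix $\delta>0$. If $n^{-1/(6|E(H)|)}\log n<p\ll1$, then
\[
-\log\PP(X_H\ge(1+\delta)\EE X_H)\sim\min\Bigl\{\frac{\delta^{r/k}}{r!},\frac{\delta}{(r-1)!\,k}\Bigr\}\,n^rp^{\binom{k-1}{r-1}}\log(1/p).
\]
\end{theorem}

They also proposed a finite-dimensional formula for general $H$ and $p\gg n^{-1/\Delta}$, based on planting ``mixed hubs''. Cook, Dembo and Pham \cite{CDP} proved the mean-field reduction for $p\gg n^{-1/\Delta'}$, where $\Delta'\le\Delta+1$ is a degree parameter of $H$. Cook and Nguyen \cite{CN} confirmed the proposed formula for classes of complete $r$-partite $r$-graphs and tight cycles, and for the Fano plane. Estimates up to a logarithmic factor, which also apply at lower densities, are in \cite{DPR}.

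We carry out both parts of the program for every $H$, almost down to the appearance threshold. Our variational problem ranges over \emph{schemes}. A scheme plants some edges, singles out a small set of \emph{roots}, and changes the joint law of the edges that agree outside the roots. The new law may depend on edges that have more of their vertices among the roots. In Section~\ref{sec:var} we define $\psi_k(H,n,p,\delta)$ as the least cost of a scheme that produces $(1+\delta)\EE X_H$ copies and has at most $k$ classes of interchangeable vertices. This is an optimization over $O_{H,k}(1)$ variables with explicit objective and constraints. We write $\psi_k^\circ$ for the same problem with no bound on the number of classes.

\begin{theorem}\label{thm:main}
Fix an $r$-graph $H$ and reals $c>0$ and $0<\eps<\delta$. The following hold for every sufficiently large constant $k$, every $p=p(n)=o(1)$, and all large $n$.
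\begin{enumerate}
\item[(a)] If $p\ge n^{-1/m(H)+c}$, then
\[
(1-\eps)\,\psi_k(H,n,p,\delta-\eps)\le-\log\PP(X_H\ge(1+\delta)\EE X_H)\le(1+\eps)\,\psi_k(H,n,p,\delta+\eps).
\]
\item[(b)] If $p\ge n^{-1/m(H)}(\log n)^k$, then the same holds with $\psi_k^\circ$ in place of $\psi_k$.
\end{enumerate}
\end{theorem}

There is no assumption of regularity, balancedness or connectivity, and there are no exceptional densities inside either range. Since $m(H)\le\Delta/r$, both ranges go polynomially below $n^{-1/\Delta}$ for every $H$. One consequence of (a) is that the leading constant exists.

\begin{corollary}\label{cor:limit}
Let $p(n)$ and $\varphi(n)>0$ be built from $n$ and real constants by arithmetic operations, $\exp$ and $\log$, with $p$ as in Theorem~\ref{thm:main}(a). For example, $p=n^{-\alpha}$ with $0<\alpha<1/m(H)$, and $\varphi=n^\beta(\log n)^{\beta'}(\log\log n)^{\beta''}$. Then for all but countably many $\delta>0$,
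\[
\lim_{n\to\infty}\frac{-\log\PP(X_H\ge(1+\delta)\EE X_H)}{\varphi(n)}\quad\text{exists in }[0,\infty].
\]
\end{corollary}

We do not solve the finite-dimensional problem in closed form. We also do not treat the polylogarithmic window above the threshold, where Poisson effects are known to take over \cite{HMS,CHMS}.

The proof looks at a $1/T$ fraction of the vertices of the conditioned hypergraph, with $T$ polylogarithmic. The cost of the edges with $j$ non-root vertices drops by a factor $T^j$, while their mutual dependence drops by more. The remaining dependence is removed by planting a few edges, and we then blow up by $T$. To bound the number of classes, we alternate the same planting step with a random halving of the classes.

Several ingredients have a history. The failure of product measures, and the role of a small set of vertices of high degree, come from \cite{CHMS}. Explaining a rare event by planting a small seed is the idea of \cite{HMS}. Removing correlations by conditioning and the chain rule was used for lower tails in \cite{KS}, and the shape of our tilted laws follows the Aldous--Hoover representation (see \cite{Aus}). We use Marton's coupling \cite{Mar} and a form of the adaptive thresholding of \cite{BGLZ}. Kuang, Sun, Wang and Zeng \cite{KSWZ} proved, by a different compression argument, that blow-ups of bounded hypergraphs nearly maximize subhypergraph counts for a given number of edges.

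\subsection{Paper organization}
Section~\ref{sec:var} sets up the variational problem. Section~\ref{sec:lower} bounds the probability from below. Section~\ref{sec:pin} proves the pinning lemma, which is used for part (1) in Section~\ref{sec:reduction} and for part (2) in Section~\ref{sec:finite}. Section~\ref{sec:proofs} completes the proofs of the results above.

\section{The variational problem}\label{sec:var}

\subsection{Notation}
We say ``graph'' for $r$-graph and identify a graph with its edge set. Put $d=|V(H)|$, let $X(G)$ be the number of copies of $H$ in $G$, and let
\[
\Psi(t)=-\log\PP(X_H\ge t).
\]
Throughout, $p=o(1)$ and $n$ is large. Implicit constants may depend on $H$ and on fixed parameters such as $c,\eps,k$, except that the constant in $O(\eps)$ depends only on $H$.

Let $h(x)=x\log x-x+1\ge0$. We write $\HH$ for entropy and $D(\alpha\|\beta)=\sum_x\beta(x)h(\alpha(x)/\beta(x))$ for relative entropy. Besides the chain rule, we often use the following standard fact. If the reference law is a function of what we already condition on, then conditioning on a further variable $s$ increases the expected relative entropy by a conditional mutual information. The increase lies between $0$ and the conditional entropy of $s$.

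\subsection{Schemes}
Split the vertex set as $R\sqcup V$, where the set $R$ of \emph{roots} satisfies $|R|\le\exp\sqrt{\log(1/p)}$. The \emph{trace} of an edge $e$ is $e\setminus R$. A \emph{site} is a set $C\subseteq V$ with $1\le|C|\le r$. For a graph $G$ and a set $S\subseteq V$, let $G[S]$ consist of the edges whose trace is a nonempty subset of $S$, and let $S(G)$ be the union of the traces of all edges of $G$. For a site $C$, put
\[
G_C=\{e\in G:e\setminus R=C\},\qquad G_{<C}=G[C]\setminus G_C.
\]
We call $G_C$ the \emph{link} of $C$. It is a subset of a set of at most $(|R|+1)^r=p^{-o(1)}$ possible edges. Let $\mu_C$ be its law in $G^{(r)}_{n,p}$, so that $(1-o(1))p^{|\ell|}\le\mu_C(\ell)\le p^{|\ell|}$. Let $\mu$ be the product of the $\mu_C$. A \emph{cluster at $C$} is a graph $K$ with $K=K[C]$ and $K_C\ne\emptyset$.

\begin{definition}
A \emph{$k$-tilt} is a function $\rho\ge0$ on clusters such that, for each cluster $K$ at $C$, we have $\rho(K)p^{|K_C|}\le p^{1/k}$, and $\rho(K)=1$ if $|K_C|>k$. The \emph{weight} of a graph $K$ with no edge inside $R$ is
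\[
w(K)=p^{|K|}\prod_{C:\,K_C\ne\emptyset}\rho(K[C]).
\]
\end{definition}

A tilt defines a law $Q$ on graphs with no edge inside $R$. Draw the links in order of increasing $|C|$, using
\[
Q_C(\ell\mid G_{<C})=\rho(G_{<C}\cup\ell)\,\mu_C(\ell)\qquad(\ell\ne\emptyset),
\]
and give the remaining probability to the empty link. This remainder is $1-o(1)$, uniformly. Hence, for $|S|\le d$ and $K=K[S]$,
\begin{equation}\label{eq:weight}
(1-o(1))\,w(K)\le Q(G[S]=K)\le w(K).
\end{equation}
The same holds for the event $G_{<C}=K$.

Given a graph $P$, a \emph{configuration} is a pair $(F,K)$ in which $F$ is a copy of $H$ on $R\cup V$, $K=K[S(F)]$, and $F\subseteq P\cup K$. It \emph{occurs} in $G$ if $G[S(F)]=K$.

\begin{definition}
A \emph{$k$-scheme} $\cS=(R,P,\rho,u)$ consists of a root set $R$, a \emph{planted} graph $P$, a $k$-tilt $\rho$, and numbers $0\le u(F,K)\le w(K)$ indexed by configurations. We require $\rho(K)=1$ and $u(F,K)=0$ whenever some link of $K$ has more than $k$ edges. Its \emph{cost} and \emph{mass} are
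\[
I(\cS)=|P|\log(1/p)+\sum_C\ \sum_{K\text{ a cluster at }C}w(K_{<C})\,p^{|K_C|}\,h(\rho(K)),
\qquad N(\cS)=\sum_{(F,K)}u(F,K).
\]
Its \emph{load} $\Lambda(\cS)$ is the least $\Lambda$ such that, for every nonempty graph $A$ with no edge inside $R$,
\begin{equation}\label{eq:load}
\sum_{(F,K):\,K[S(A)]=A}u(F,K)\le\Lambda\,w(A).
\end{equation}
\end{definition}

The mass is essentially the expected number of copies that the scheme claims. The load bounds how many of them rely on one random piece $A$, so a small load gives concentration. A $k$-scheme is also a $(k+1)$-scheme. We can add \emph{idle} non-root vertices, on which nothing is planted, $\rho=1$ and $u=0$, without changing cost, mass or load.

To \emph{blow up} a scheme, replace each vertex $i$ by a class of $x_i\ge0$ vertices, which are roots if $i$ is. An edge, cluster or configuration is \emph{transversal} if its vertices lie in distinct classes. Transversal objects inherit membership in $P$ and the values of $\rho$ and $u$. Other edges are not planted, other clusters have $\rho=1$, and other configurations have $u=0$. The cost, the mass and the left side of \eqref{eq:load} are then multilinear polynomials in the $x_i$ with nonnegative coefficients: each term of the original sum is multiplied by $\prod x_i$, taken over the vertices it involves (outside $A$, in the last case). A scheme \emph{has $b$ classes} if it is a blow-up of a scheme on at most $b$ vertices.

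\begin{definition}
With $t=(1+\delta)\EE X_H$, let
\begin{multline*}
\psi_k(H,n,p,\delta)=\inf\bigl\{I(\cS):\ \cS\text{ is a $k$-scheme on $n$ vertices with $k$ classes,}\\ N(\cS)\ge t\text{ and }\Lambda(\cS)\le t/\log n\bigr\}.
\end{multline*}
Define $\psi_k^\circ$ in the same way without the restriction to $k$ classes.
\end{definition}

The variables in $\psi_k$ are the class sizes and the values of $\rho$ and $u$ on at most $k$ vertices. There are boundedly many choices for $R$ and $P$ on those vertices.

\begin{example}
Schemes with $R=\emptyset$ and $\rho\equiv1$ only plant edges. Up to an arbitrarily small fraction of their edges, they include the unions of mixed hubs in \cite{LiZ}.
\end{example}

\begin{example}
Let $r=3$ and $R=\{a,b\}$. Setting $\rho(\{axy,bxy\})=\lambda$ for all $x,y$ multiplies the number of pairs that form edges with both roots by about $\lambda$, without prescribing where these pairs lie. The cost is about $\binom n2p^2h(\lambda)$. Setting instead $\rho(\{abx,xyz\})=\lambda$ for all $x,y,z$ raises the degrees of those vertices $x$ that happen to form an edge with $a$ and $b$.
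\end{example}

\subsection{The two reductions}
The next two theorems are parts (1) and (2) of the program. They allow an arbitrary target $t$.

\begin{theorem}[Reduction to schemes]\label{thm:reduction}
Fix $H$ and $c,\eps>0$. There is $k$ such that, if $n^{-r}\le p\le n^{-c}$ and $(\log n)^k\le\Psi(t)<\infty$, then some $k$-scheme on $n$ vertices with at most $(\log n)^k$ roots satisfies
\[
I\le(1+\eps)\Psi(t),\qquad N\ge(1-\eps)t,\qquad\Lambda\le t(\log n)^k/\Psi(t).
\]
\end{theorem}

\begin{theorem}[Reduction to finitely many classes]\label{thm:finite}
Fix $H$ and $c,\eps>0$. There is $k$ such that, if $n^{-r}\le p\le n^{-c}$ and $n^c\le\Psi(t)<\infty$, then some $k$-scheme on $n$ vertices with $k$ classes satisfies
\[
I\le(1+\eps)\Psi(t),\qquad N\ge(1-\eps)t,\qquad\Lambda\le t\,n^{-\Omega(1)}.
\]
\end{theorem}

\section{Lower bound on the probability}\label{sec:lower}

\begin{lemma}\label{lem:conc}
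Let $\cS$ be a $k$-scheme with $\Lambda=o(N)$, and let $G\sim Q$. With probability $1-o(1)$,
\[
\Xi:=\sum_{(F,K)\text{ occurring in }G}\frac{u(F,K)}{w(K)}=(1+o(1))N.
\]
\end{lemma}

\begin{proof}
Terms with $w(K)=0$ are omitted. By \eqref{eq:weight}, $\EE\Xi=(1-o(1))N$. Two configurations $(F,K)$ and $(F',K')$ can both occur only if $K$ and $K'$ induce the same graph $A$ on $S(F)\cap S(F')$. They then do so with probability at most $w(K)w(K')/w(A)$. Pairs with $A=\emptyset$ contribute at most $N^2$ to $\EE\Xi^2$. Given $(F,K)$ there are at most $2^d$ choices of $A$, so by \eqref{eq:load} the other pairs contribute at most $2^d\Lambda N$. Apply Chebyshev's inequality.
\end{proof}

\begin{prop}\label{prop:lower}
If $\cS$ is a $k$-scheme on $n$ vertices with $\Lambda=o(N)$, then for fixed $\eps>0$,
\[
\Psi((1-\eps)N)\le(1+o(1))I(\cS)+O(1).
\]
\end{prop}

\begin{proof}
Fix $C$ and $G_{<C}$, and let $x,y=o(1)$ be the probabilities of a nonempty link under $Q_C$ and $\mu_C$. The nonempty links contribute at least $y\,h(x/y)\ge(x-y)^2/(2\max\{x,y\})$ to $D(Q_C\|\mu_C)$, by convexity. The empty link contributes at most $(x-y)^2/(1-y)$, which is negligible in comparison. Thus
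\[
D(Q_C\|\mu_C)\le(1+o(1))\sum_{\ell\ne\emptyset}p^{|\ell|}h(\rho(G_{<C}\cup\ell)).
\]
The chain rule and \eqref{eq:weight} give $D(Q\|\mu)\le(1+o(1))(I(\cS)-|P|\log(1/p))$.

Let $\mathcal E$ be the event $X(P\cup G)\ge(1-\eps)N$. At most one configuration occurs for each $F$, so $X(P\cup G)\ge\Xi$, and $Q(\mathcal E)=1-o(1)$ by Lemma~\ref{lem:conc}. By data processing, $-\log\mu(\mathcal E)\le(D(Q\|\mu)+\log2)/Q(\mathcal E)$. Finally, conditioning on $P\subseteq G_{n,p}^{(r)}$ shows that $\PP(X_H\ge(1-\eps)N)\ge p^{|P|}\mu(\mathcal E)$.
\end{proof}

\section{A pinning lemma}\label{sec:pin}

We now turn a random graph whose law is close to a tilted law into a scheme. Order the sites so that smaller sites come first, and let $G_{\prec C}$ denote the links that precede $C$. Let $\cF_j$ denote the links of all sites of size at most $j$. A family of sites is \emph{closed} if it contains all nonempty subsets of its members.

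In this section $n^{-r}\le p\le n^{-c}$, there are at most $2n$ vertices, and we are given a $k$-tilt $\rho$, a graph $P$, an integer $T\ge1$, and reals $\kappa\ge T^r$ and $t>0$. We are also given a random graph $G$ with no edge inside $R$, and a closed family $\cD_0$. The links of $G$ on $\cD_0$ are deterministic and contained in $P$, and all its other links have at most $k$ edges. We assume:
\begin{enumerate}
\item[(A)] $\displaystyle\sum_{C\notin\cD_0}T^{|C|}\,\EE\KL{\Law(G_C\mid G_{\prec C})}{Q_C(\cdot\mid G_{<C})}\le\kappa$;
\item[(B)] there are numbers $0\le a(F,K)\le T^{|S(F)|}$ whose sum $a(G)$ over the configurations occurring in $G$ is at least $t$ with probability $1-o(1)$.
\end{enumerate}
Put
\[
\Phi(G)=\sum_{C\notin\cD_0}T^{|C|}\sum_{\ell\ne\emptyset}p^{|\ell|}h(\rho(G_{<C}\cup\ell)),
\qquad J=\sum_{e\in P}T^{|e\setminus R|}\log(1/p)+\EE\Phi(G).
\]

\begin{lemma}[Pinning]\label{lem:pin}
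Fix $0<\eps<1$ and put $M=M(\eps)=\lceil2^{d+4}\eps^{-2}\rceil$. Let $L_1,\dots,L_{M+1}\ge1$ satisfy $L_{i+1}\ge L_i\log^2n$. Then for some $i\le M$ there is a $k$-scheme $\cS$ on $R\cup V$ such that blowing up each non-root by $T$ gives a scheme with
\[
I\le(1+3\eps)J+O(L_i\kappa\log n),\qquad N\ge(1-2\eps)t,\qquad\Lambda\le\frac{t\,T^r}{L_{i+1}\kappa}.
\]
Suppose also that $T=\kappa=1$ and $\cD_0=\emptyset$, that $P$, $\rho$ and $a=u/w$ come from a scheme with $b$ classes, and that the law of $G$ is invariant under permutations within these classes. Then $\cS$ can be chosen to have $b+O(L_i)$ classes.
\end{lemma}

\begin{proof}
\emph{Step 1: choosing the sites to pin.}
Put $\kappa_j=\kappa T^{-j}\ge1$. Given $G$, select at most one occurring configuration, choosing $(F,K)$ with probability $a(F,K)/\max\{t,a(G)\}$. By (B), one is selected with probability $1-o(1)$. Let $S=S(F)$ for the selected configuration, and $S=\emptyset$ if there is none.

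Let $s_0$ be constant. In round $i=1,\dots,M+1$, put
\[
\lambda_C^{(i)}=\PP(C\subseteq S\mid\cF_{|C|},s_{i-1}),
\]
and call $C$ \emph{heavy} if $\lambda^{(i)}_C>1/(L_i\kappa_{|C|})$. Let $s_i$ consist of $s_{i-1}$ and the list of heavy sites $C$ with their graphs $G[C]$. Let $\cD_i$ be the smallest closed family containing $\cD_{i-1}$ and these sites.

At most $2^dL_i\kappa_j$ sites of size $j$ are heavy in round $i$, and each entry of the list has $n^{O(1)}$ possible values. Since $\kappa_j$ is nonincreasing, $\cD_i\setminus\cD_0$ has $O(L_i\kappa_j)$ sites of size $j$. In each round, the entries for sites of size less than $j$ are determined by $\cF_{j-1}$ and the earlier rounds. Therefore $\HH(s_i\mid\cF_{j-1})=O(L_i\kappa_j\log n)$. Together with (A) and the chain rule, this gives
\begin{equation}\label{eq:klj}
\sum_{|C|=j,\ C\notin\cD_0}\EE\KL{\Law(G_C\mid G_{\prec C},s_i)}{Q_C(\cdot\mid G_{<C})}=O(L_i\kappa_j\log n).
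\end{equation}

The set $S$ contains at most $2^d$ sites. So for some $i\le M$ it contains a site of $\cD_{i+1}\setminus\cD_i$ with probability at most $2^d/M\le\eps^2/16$. Fix this $i$, and write
\[
\cD=\cD_i,\qquad\lambda_C=\lambda_C^{(i+1)},\qquad\theta_j=1/(L_{i+1}\kappa_j).
\]
Call the sites in $\cD$ \emph{pinned}. Say that the selection is \emph{light} if a configuration is selected and $\lambda_C\le\theta_{|C|}$ for every unpinned site $C\subseteq S$. This fails with probability at most $\eps^2/8$.

By Markov's inequality, $\EE[\Phi(G)\mid s_i]\le(1+\eps)\EE\Phi(G)$ with probability at least $\eps/2$. Using Markov's inequality twice more, we can fix such a value of $s_i$ for which the selection is light with conditional probability at least $1-\eps$, and \eqref{eq:klj} holds conditionally for all $j$. \emph{From now on we condition on this value.} The pinned links are now deterministic. Let $\Pi$ be their union.

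\smallskip\emph{Step 2: a coupling.}
For each unpinned $C$ we construct a \emph{table} $\xi_C$. It has one entry $\xi_C(K)$ for each graph $K=K_{<C}$, and its entries are independent with laws $Q_C(\cdot\mid K)$. Put $\nu_C=\Law(G_C\mid G_{\prec C})$. Given $G$, and independently for different $C$, draw $\xi_C(G_{<C})$ from its conditional law given $G_C$ in a maximal coupling of $\nu_C$ and $Q_C(\cdot\mid G_{<C})$. Draw the other entries independently. Each table then has its prescribed law and is independent of all earlier links and tables. Given $G$, the tables are independent of the selection.

Let $E_C$ be the event $\xi_C(G_{<C})\ne G_C$. Put $\alpha_C=\PP(E_C\mid G)$ and $\alpha'_C=\PP(E_C\mid\text{all tables})$. These depend only on the links, respectively the tables, up to and including $C$. In a maximal coupling of laws $\beta,\beta'$, the probability of disagreement given that the first variable equals $x$ is $(1-\beta'(x)/\beta(x))_+$. Its mean square is at most $4\sum_x(\sqrt{\beta(x)}-\sqrt{\beta'(x)})^2$, which is at most both $4D(\beta\|\beta')$ and $4D(\beta'\|\beta)$. Apply this in both directions, using Jensen's inequality for $\alpha'_C$. By \eqref{eq:klj},
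\begin{equation}\label{eq:marton}
\sum_{|C|=j,\ C\notin\cD}\EE\bigl[\alpha_C^2+(\alpha'_C)^2\bigr]=O(L_i\kappa_j\log n)=O\Bigl(\frac1{\theta_j\log n}\Bigr).
\end{equation}

Define $G'$ by $G'_C=G_C$ on $\cD$ and $G'_C=\xi_C(G'_{<C})$ elsewhere. If no $E_C$ holds in some closed family, then $G'=G$ on that family, by induction on $|C|$. Let $\cG$ be the event that the selection is light and no $E_C$ with $C\subseteq S$ holds. For unpinned $C$ of size $j$ we have
\[
\PP(E_C,\ C\subseteq S,\ \lambda_C\le\theta_j)=\EE\bigl[\alpha_C\lambda_C\one_{\lambda_C\le\theta_j}\bigr],
\qquad\sum_{|C|=j}\lambda_C^2\one_{\lambda_C\le\theta_j}\le2^d\theta_j.
\]
So Cauchy--Schwarz and \eqref{eq:marton} give $\PP(\cG)\ge1-\eps-o(1)$.

A \emph{pattern} $\tau$ assigns links to a closed family of sites covering at most $d$ vertices, with the correct links at pinned sites. Let $Q'(\tau)$ be the probability that $G'$ agrees with $\tau$. It is a product of one factor $Q_C$ for each unpinned site of $\tau$. Let $\pi(\tau)$ be the probability that $\cG$ holds, all sites of $\tau$ lie in $S$, and $G$ agrees with $\tau$. If a largest unpinned site $C$ of $\tau$ has size $j$, then
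\begin{equation}\label{eq:spread}
\pi(\tau)\le\theta_j\,Q'(\tau).
\end{equation}
Indeed, on the event defining $\pi(\tau)$, we have $C\subseteq S$ and $\lambda_C\le\theta_j$, and $G'$ agrees with $\tau$. The last event depends only on tables of sites of size at most $j$, and these are independent of $S$ given $\cF_j$.

\smallskip\emph{Step 3: deficient patterns are rarely selected.}
Call a pattern $\tau$ \emph{deficient} if its sites are the nonempty proper subsets of some site, and
\[
Q'(\tau)>(1+\eps)\,\PP(G\text{ agrees with }\tau).
\]
We claim that $\beta:=\sum_{\tau\text{ deficient}}\pi(\tau)$ is $o(1)$. Note that $\beta\le2^d$. Define
\[
Z(G)=\sum_{\tau\text{ deficient}}\frac{\pi(\tau)}{Q'(\tau)}\one[G\text{ agrees with }\tau],
\]
and let $Z_C$ be the part of this sum in which $C$ is a site of $\tau$. Then $\EE Z(G')=\beta$ and $\EE Z(G)\le\beta/(1+\eps)$, while $Z(G')-Z(G)\le\sum_{C\notin\cD}Z_C(G')\one_{E_C}$. Hence
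\begin{equation}\label{eq:beta}
\frac{\eps\beta}{1+\eps}\le\sum_{C\notin\cD}\EE\bigl[\bar Z_C\,\alpha'_C\bigr],
\end{equation}
where $\bar Z_C$ is the expectation of $Z_C(G')$ given the tables of sites of size at most $j=|C|$. Writing $\tau^j$ for the restriction of $\tau$ to such sites, we have
\[
\bar Z_C=\sum_{\tau\ni C}\frac{\pi(\tau)}{Q'(\tau^j)}\one[G'\text{ agrees with }\tau^j],
\qquad
\EE\bar Z_C^2=\sum_{\tau_1,\tau_2\ni C}\frac{\pi(\tau_1)\pi(\tau_2)}{Q'(\tau_1^j\cap\tau_2^j)}.
\]
The sums are over deficient patterns, and in the second sum $\tau_1^j$ and $\tau_2^j$ must agree on their common sites. Given $\tau_1$, there are $O(1)$ choices for $\tau_0=\tau_1^j\cap\tau_2^j$. For each, the sum of $\pi(\tau_2)$ is at most $2^d\pi(\tau_0)\le2^d\theta_jQ'(\tau_0)$, by \eqref{eq:spread}. Thus $\sum_{|C|=j,\,C\notin\cD}\EE\bar Z_C^2=O(\theta_j)$. By Cauchy--Schwarz and \eqref{eq:marton}, the right side of \eqref{eq:beta} is $O((\log n)^{-1/2})$, as claimed.

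\smallskip\emph{Step 4: the scheme.}
Plant $P\cup\Pi$. For $U\subseteq V$ with $|U|\le d$ and $K=K[U]$, put $\hat K=K\cup\Pi[U]$, viewed as a pattern on all sites in $U$. Call $K$ \emph{clean on $U$} if its links have at most $k$ edges, its links at pinned sites are empty, and $\hat K$ has no deficient restriction. Then $K[U']$ is clean on $U'$ for every $U'\subseteq U$.

For a cluster $K$ at $C$, let $\rho^*(K)=\rho(\hat K)$ if $K$ is clean on $C$, and $\rho^*(K)=1$ otherwise. Let $w^*$ be the corresponding weight. As in \eqref{eq:weight}, for clean $K$,
\begin{equation}\label{eq:wstar}
(1-o(1))\,w^*(K)\le Q'(\hat K)\le w^*(K),
\end{equation}
and likewise for $K_{<C}$ when $K$ is a clean cluster. For $K$ clean on $S(F)$, let
\[
u^*(F,K)=t\,T^{-|S(F)|}\,\PP\bigl(\cG\text{ holds and }(F,\hat K)\text{ is selected}\bigr),
\]
and let $u^*=0$ otherwise. On this event $G'$ agrees with $\hat K$. Given $G$ and the tables, $(F,\hat K)$ is selected with probability at most $T^{|S(F)|}/t$. So $u^*(F,K)\le Q'(\hat K)\le w^*(K)$, and $\cS=(R,P\cup\Pi,\rho^*,u^*)$ is a $k$-scheme.

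Now blow up by $T$. The mass is at least $t(\PP(\cG)-\beta)\ge(1-2\eps)t$. For a transversal copy of $A$, the left side of \eqref{eq:load} vanishes unless $A$ is clean on $S(A)$. In that case it is at most $t\,\pi(\hat A)\le t\,\theta_r\,w^*(A)$, by \eqref{eq:spread} and \eqref{eq:wstar}. This is the stated bound on the load.

The edges of $\Pi\setminus P$ cost $\sum_jO(L_i\kappa_j)T^j\log(1/p)=O(L_i\kappa\log n)$. If $K$ is a clean cluster at $C$, then $\hat K_{<C}$ is not deficient, so
\[
w^*(K_{<C})\le(1+\eps+o(1))\,\PP(G_{<C}=\hat K_{<C}).
\]
Other clusters cost nothing. So the tilt costs at most $1+\eps+o(1)$ times $\EE[\Phi(G)\mid s_i]$, and the bound on $I$ follows.

\smallskip\emph{Step 5: symmetry.}
Under the additional assumptions, the construction of $s_i$ commutes with permutations within classes. Make each of the $O(L_i)$ vertices in pinned sites or in edges of $\Pi$ a class of its own. Permutations within the new classes fix $s_i$. They therefore preserve the conditional law of $G$, the deficient patterns, $P\cup\Pi$ and $\rho^*$. Average $u^*$ over these permutations, which preserves the mass, the inequality $u^*\le w^*$ and the bound on the load. Objects that are not transversal for the new classes are not transversal for the old ones, so they are not planted, have $\rho^*=1$, or have $u^*=0$, respectively. Hence $\cS$ is a blow-up with the new classes.
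\end{proof}

\section{Reduction to the variational problem}\label{sec:reduction}

We prove Theorem~\ref{thm:reduction}. We may take $\eps$ small and allow errors $O(\eps)$. Write $\Psi=\Psi(t)$, put $M=M(\eps)$ and $T=\lceil(\log n)^{4M+4}\rceil$, and take $k$ large in terms of $H,c,\eps$. In particular, $k\ge2r/(c\eps)$, and $\Psi$ exceeds the fixed powers of $T$ that appear below.

\subsection{Choosing the roots}
For a graph with $X\ge t$ copies of $H$, at most $dT^{d+1}$ vertices lie in at least $T^{-d-1}X$ copies. This set of vertices and the graph induced on it have $e^{o(\Psi)}$ possible values. Fix the most likely values $R$ and $P_0$ on the upper tail event, and put $V=[n]\setminus R$. Let $G$ consist of the edges not inside $R$, conditioned on the upper tail event and these values. Then the law of $G$ is invariant under permutations of $V$, and
\begin{equation}\label{eq:total}
\KL{\Law(G)}{\mu}\le(1+o(1))\Psi.
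\end{equation}
Moreover $X(P_0\cup G)\ge t$, and each vertex of $V$ lies in at most a $T^{-d-1}$ fraction of the copies.

\subsection{Passing to a subset}
For a site $C$ of size $j$ and a set $Z\subseteq V\setminus C$ of size $z$, put
\[
f_j(z)=\EE\KL{\Law\bigl(G_C\bigm|G[C\cup Z]\setminus G_C\bigr)}{\mu_C}.
\]
By symmetry this depends only on $j$ and $z$, and it is nondecreasing in $z$. Expose first the links of sites meeting $Z$, and then the other links in order. The chain rule and \eqref{eq:total} give
\[
\sum_j\binom{|V|-z}{j}f_j(z)\le(1+o(1))\Psi.
\]
Let $y=\lfloor|V|/T\rfloor$ and $g(z)=\sum_jT^j\binom yjf_j(z)$. Then $g(z)\le(1+o(1))\Psi$ for $z\le\sqrt T\,y$, since such $z$ are $o(n)$. So we can choose $z$ with $z+y\le\sqrt T\,y$ and $g(z+y)-g(z)=O(\Psi/\sqrt T)$.

Fix disjoint $Y,Z\subseteq V$ of sizes $y,z$. Let $\zeta$ consist of the links of the sites in $Y\cup Z$ that meet $Z$. \emph{From now on the non-root vertex set is $Y$}: all sites lie in $Y$, and $\cF_j$ and $G_{\prec C}$ refer to these sites. Put $q_C=\Law(G_C\mid G_{<C},\zeta)$. For $|C|=j$, both $\EE D(q_C\|\mu_C)$ and $\EE D(\Law(G_C\mid G_{\prec C},\zeta)\|\mu_C)$ lie between $f_j(z)$ and $f_j(z+y)$. Their difference is $\EE D(\Law(G_C\mid G_{\prec C},\zeta)\|q_C)$. Therefore
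\begin{align}
\sum_CT^{|C|}\,\EE D(q_C\|\mu_C)&\le(1+o(1))\Psi,\label{eq:cost}\\
\sum_CT^{|C|}\,\EE\KL{\Law(G_C\mid G_{\prec C},\zeta)}{q_C}&=O(\Psi/\sqrt T).\label{eq:corr}
\end{align}

Let $X_Y$ be the sum of $T^{|S(F)|}$ over copies $F\subseteq P_0\cup G[Y]$ of $H$. We claim that
\begin{equation}\label{eq:XY}
\PP(X_Y\ge(1-\eps)t)=1-o(1).
\end{equation}
By symmetry we may fix $G$ and choose $Y$ uniformly at random. Put $X=X(P_0\cup G)$. A given set of $j\le2d$ vertices lies in $Y$ with probability between $(1-o(1))T^{-j}$ and $T^{-j}$. Thus $\EE X_Y=(1-o(1))X$. At most $dT^{-d-1}X^2$ pairs of copies share a non-root vertex, so $\EE X_Y^2\le X^2+dT^{-1}X^2$. The claim follows.

\subsection{Planting the likely links and the large links}
The laws $q_C$ need not come from a $k$-tilt. Call $C$ \emph{firm} if $G_C\ne\emptyset$ and either $|G_C|>k$ or $q_C(\{\ell\ne\emptyset\})\ge p^\eps$. Let $W_C=G_C$ if $C$ is firm, and $W_C=\emptyset$ otherwise. Let $\tilde q_C$ be $q_C$ conditioned on $C$ not being firm. If that has probability zero, let $\tilde q_C$ be the point mass at $\emptyset$.

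Condition on $G_{<C}$ and $\zeta$. Let $x$ be the probability that $C$ is firm, and let $x'=\EE|W_C|$. Since $\sum_{\ell\ne\emptyset}(2(|R|+1)^r)^{-|\ell|}\le1$,
\[
\HH(W_C)\le x\log(e/x)+x'\log\bigl(2(|R|+1)^r\bigr).
\]
If $q_C(\{\ell\ne\emptyset\})\ge p^\eps$, then $x'\ge x\ge p^\eps$, so $x\log(e/x)\le x'(1+\eps\log(1/p))$. Otherwise $x'\ge kx$, and
\[
x\log(e/x)\le xr\log n+n^{-r}\le\eps x'\log(1/p)+n^{-r}.
\]
In both cases $\HH(W_C)\le2\eps x'\log(1/p)+n^{-r}$. On the other hand, conditioning on $W_C$ shows that
\[
D(q_C\|\mu_C)+\HH(W_C)\ge x'\log(1/p)+(1-x)D(\tilde q_C\|\mu_C).
\]
Put $B=\sum_CT^{|C|}|W_C|\log(1/p)$. Summing over $C$ and using \eqref{eq:cost}, we obtain
\begin{equation}\label{eq:firm}
\EE\Bigl[(1-2\eps)B+\sum_{C\text{ not firm}}T^{|C|}D(\tilde q_C\|\mu_C)\Bigr]\le(1+o(1))\Psi.
\end{equation}

Let $\zeta'$ list the firm sites $C$ with their graphs $G[C]$, and let $\cD_0$ be the closed family they generate. We claim that
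\begin{equation}\label{eq:corr2}
\EE\sum_{C\notin\cD_0}T^{|C|}\KL{\Law(G_C\mid G_{\prec C},\zeta,\zeta')}{\tilde q_C}=O(\Psi/\sqrt T).
\end{equation}
Fix $j$. The terms of \eqref{eq:corr} with $|C|=j$ add up to $T^j$ times the expected relative entropy of the links of size-$j$ sites, given $(\cF_{j-1},\zeta)$, with respect to $\bigotimes_{|C|=j}q_C$. Condition both laws on $(W_C)_{|C|=j}$. By the chain rule this does not increase the expected relative entropy. The second law remains a product, with factors $\tilde q_C$ at the sites that are not firm.

What remains of $\zeta'$ is determined by the links of firm sites of size greater than $j$, and the links of their subsets that are not firm. The latter have at most $k$ edges each. By \eqref{eq:firm}, these two sets of edges have expected size $O(\Psi/(T^{j+1}\log n))$, and hence entropy $O(\Psi/T^{j+1}+\log n)$. Conditioning on them adds $O(\Psi/T)$ after multiplication by $T^j$. This proves \eqref{eq:corr2}.

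\subsection{Proof of Theorem~\ref{thm:reduction}}
Given $\zeta$, define $\rho(G_{<C}\cup\ell)=\tilde q_C(\ell)/\mu_C(\ell)$ for $1\le|\ell|\le k$ and for the possible values of $G_{<C}$. Put $\rho=1$ on all other clusters. Since $\tilde q_C(\ell)\le2p^\eps$ for $\ell\ne\emptyset$, this is a $k$-tilt. The laws $Q_C$ and $\tilde q_C$ agree on links with between $1$ and $k$ edges. On the empty link they differ by $\mu_C(\{|\ell|>k\})\le n^{-r}$. So \eqref{eq:corr2} also holds with $Q_C$ in place of $\tilde q_C$.

Let $P$ be the union of $P_0$ and the links on $\cD_0$. Then
\begin{align*}
\sum_{e\in P}T^{|e\setminus R|}\log(1/p)&\le(1+2^rk/T)B+o(\Psi),\\
\Phi(G)&\le(1+o(1))\sum_{C\text{ not firm}}T^{|C|}D(\tilde q_C\|\mu_C).
\end{align*}
By \eqref{eq:firm}, the conditional expectation $J$ of the sum of the left sides, given $(\zeta,\zeta')$, has mean at most $(1+O(\eps))\Psi$. As in Step 1 of Lemma~\ref{lem:pin}, Markov's inequality with \eqref{eq:XY} and \eqref{eq:corr2} gives a value of $(\zeta,\zeta')$ for which the conditional law of $G[Y]$ has the following properties:
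\begin{itemize}
\item $J\le(1+O(\eps))\Psi$;
\item (A) holds with $\kappa=\Theta(\Psi/\sqrt T)$;
\item (B) holds with $a(F,K)=T^{|S(F)|}$ and target $(1-\eps)t$.
\end{itemize}
Apply Lemma~\ref{lem:pin} with $L_i=(\log n)^{2i}$. By the choice of $T$, we have $L_M\kappa\log n=o(\Psi)$. The blown-up scheme has $|R|+Ty\le n$ vertices, cost at most $(1+O(\eps))\Psi$, mass at least $(1-O(\eps))t$, and load at most $tT^{r+1}/\Psi$. Adding idle vertices completes the proof. \qed

\section{Reduction to finitely many parameters}\label{sec:finite}

\subsection{Halving the classes}
In a $k$-scheme, every cluster with $\rho\ne1$ and every configuration with $u>0$ has at most $v=d+2^dkr$ vertices.

\begin{lemma}\label{lem:halve}
Let $\cS$ be a $k$-scheme with $b$ classes, and let $b'\le b$ be sufficiently large in terms of $v$. The class sizes can be changed so that at most $b'$ classes are nonempty, the load is multiplied by at most $(2b/b')^{7v}$, and each of the cost, the mass, the number of vertices and the number of roots is multiplied by $1+O_v(b'^{-1/2})$.
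\end{lemma}

We only use this with $R=\emptyset$, or with polylogarithmically many roots and $p\le n^{-c}$, so the bound on $|R|$ is preserved.

\begin{proof}
The four quantities are multilinear polynomials $f$ in the class sizes $x_i$, with nonnegative coefficients and degree at most $v$. Ignore those that vanish. Suppose that exactly $b$ classes are nonempty. The numbers $\iota_i(f)=x_i\partial_if(x)/f(x)$ satisfy $\sum_i\iota_i(f)\le v$. So at least $b/2$ classes have $\iota_i(f)\le8v/b$ for all four $f$. Multiply the sizes of these classes independently by $0$ or $2$, with equal probabilities, and call the result $x'$.

Then $\EE f(x')=f(x)$. Two monomials are independent unless they share a randomized variable, in which case their covariance is at most $2^v$ times the product of their means. Hence
\[
\operatorname{Var}f(x')\le2^vf(x)^2\sum_{i\text{ randomized}}\iota_i(f)^2\le2^{v+3}v^2f(x)^2/b.
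\]
So for some outcome at most $0.9b$ classes are nonempty and each $f$ changes by a factor $1+O_v(b^{-1/2})$. The load grows by a factor at most $2^v$. Repeat until at most $b'$ classes remain. The errors form a geometric series, and there are at most $1+7\log_2(b/b')$ steps.
\end{proof}

Halving may increase the load so much that the count is no longer concentrated. Pinning repairs this.

\begin{lemma}\label{lem:repair}
Let $n^{-r}\le p\le n^{-c}$ and $k\ge2r/c$. Suppose that a $k$-scheme on at most $2n$ vertices has $b$ classes, cost $I$, mass $N$ and load $o(N)$. Let $\eps$ and $L_1,\dots,L_{M+1}$ be as in Lemma~\ref{lem:pin}. Then for some $i\le M$ there is a $k$-scheme with the same vertices and roots that has $b+O(L_i)$ classes, cost at most $(1+4\eps)I+O(L_i\log n)$, mass at least $(1-3\eps)N$, and load at most $N/L_{i+1}$.
\end{lemma}

\begin{proof}
Let $G$ have law $Q$ conditioned on all links having at most $k$ edges. This event has probability at least $1-O(n^r)p^{(1-o(1))k}=1-o(1)$. So (A) holds with $T=\kappa=1$ and $\cD_0=\emptyset$. By Lemma~\ref{lem:conc}, (B) holds with $a=u/w$ and target $(1-\eps)N$. By \eqref{eq:weight}, $J\le(1+o(1))I$. Apply both parts of Lemma~\ref{lem:pin}.
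\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
Again we take $\eps$ small and allow errors $O(\eps)$. Take the $k$-scheme from Theorem~\ref{thm:reduction}, with $k\ge2r/c$. It has $n$ classes of size one, and $\Lambda/N\le n^{-c/2}$. Let $M=M(\eps)$, and fix $\eta>0$ with $3\eta(8v)^M\le c/2$.

Suppose that the current scheme has $b>n^{3\eta}$ classes and $\Lambda/N\le n^{-\eta}$. Use Lemma~\ref{lem:halve} with $b'=\lceil b\,n^{-\eta/(14v)}\rceil$. The four quantities change by factors $1+o(1)$, and now $\Lambda/N=O(n^{-\eta/2})$. Next use Lemma~\ref{lem:repair} with accuracy $\eps\eta/(15v)$ and $L_i=n^\eta(\log n)^{2i}$. The result has at most $2b'$ classes and again $\Lambda/N\le n^{-\eta}$. The additive error in the cost is $n^{\eta+o(1)}=o(\Psi(t))$. After at most $15v/\eta$ such rounds there are at most $n^{3\eta}$ classes. The cost is still at most $(1+O(\eps))\Psi(t)$, and the mass is at least $(1-O(\eps))t$.

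Apply Lemma~\ref{lem:repair} once more, with accuracy $\eps$ and $L_i=n^{3\eta(8v)^i}$. For some $i\le M$ we get $O(L_i)$ classes and $\Lambda/N=O(L_i^{-8v})$. By the choice of $\eta$, the additive error in the cost is $o(\Psi(t))$. Now use Lemma~\ref{lem:halve} with $b'$ a constant so large that the relative errors are at most $\eps/v$. Afterwards $\Lambda/N=O(L_i^{-v})=n^{-\Omega(1)}$.

The scheme has at most $(1+2\eps/v)n$ vertices. Shrink every class of size at least $\sqrt n$ by the factor $1-3\eps/v$, rounding down. This leaves at most $n$ vertices, does not increase the cost or the load, and multiplies the mass by at least $1-O(\eps)$. Add a class of idle vertices, scale $u$ down if $N>t$, and replace $k$ by $\max\{k,b'+1\}$. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $t=(1+\delta)\EE X_H$ and $q=|E(H)|$. Since $p=o(1)$, $\Psi(t)$ is finite. We first check that it is large. The Kim--Vu inequality \cite{KV} states that, for $\lambda>1$,
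\[
\PP\bigl(|X_H-\EE X_H|>C_q\sqrt{E_0E_1}\,\lambda^q\bigr)=O\bigl(n^{r(q-1)}e^{-\lambda}\bigr).
\]
Here $E_1$ is the largest expectation of a partial derivative of positive order of $X_H$ in the edge indicators, and $E_0=\max\{E_1,\EE X_H\}$. As $n^{|V(J)|}p^{|E(J)|}\ge np^{m(H)}$ for nonempty $J\subseteq H$, we have $E_1=O(\EE X_H/(np^{m(H)}))$. Thus
\begin{equation}\label{eq:KV}
\Psi(t)\ge\Omega\bigl((np^{m(H)})^{1/(2q)}\bigr)-O(\log n).
\end{equation}
In particular $\Psi(t)\to\infty$, and the upper bounds in (a) and (b) follow from Proposition~\ref{prop:lower}.

For the lower bounds, suppose first that $p\le n^{-1/(7q)}$. Note that $p\ge n^{-r}$, because $m(H)\ge1/r$. In case (a), \eqref{eq:KV} gives $\Psi(t)\ge n^{\Omega(1)}$, and Theorem~\ref{thm:finite} supplies the required scheme. In case (b), \eqref{eq:KV} makes $\Psi(t)$ exceed any prescribed power of $\log n$ once $k$ is large, and Theorem~\ref{thm:reduction} supplies it.

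Now suppose that $p>n^{-1/(7q)}$. Since $\psi_k^\circ\le\psi_k$, it suffices to prove (a), and we may take $\eps$ small and allow errors $O(\eps)$. Put $I_p(x)=p\,h(x/p)+(1-p)h(\frac{1-x}{1-p})$. By \cite[Theorem 2.1]{LiZ}, which applies for $n^{-1/(6q)}\log n<p\ll1$, there are edge weights $x_e\in[0,1]$ with $\sum_eI_p(x_e)\le(1+o(1))\Psi(t)$ whose $H$-homomorphism density is at least $(1+\delta)p^q$. Non-injective maps contribute $O(1/n)=o(p^q)$, so $\sum_F\prod_{e\in F}x_e\ge(1-o(1))t$.

Take $R=\emptyset$, so that the clusters are single edges. If $x_e<p^\eps$, put $\rho(\{e\})=x_e/p$. Otherwise put $\rho(\{e\})=1$, and plant $e$ independently with probability $x_e$. Let $u(F,F\setminus P)=w(F\setminus P)$, with $u=0$ on other configurations. This is a $k$-scheme for $k\ge1/\eps$.

We have $p\,h(x/p)\le I_p(x)$, and $(1-2\eps)x\log(1/p)\le I_p(x)$ for $x\ge p^\eps$. So the expected cost is at most $(1+O(\eps))\Psi(t)$. The mass has mean at least $(1-o(1))t$ and variance $O(n^{2d-r})=o(t^2)$. Hence some outcome has cost at most $(1+O(\eps))\Psi(t)$ and mass at least $(1-\eps)t$. Every scheme without roots on at most $2n$ vertices has load $O(n^{d-r})=o(t/\log n)$, because $w(K)\le w(A)$ for $A\subseteq K$. We can therefore apply Lemma~\ref{lem:halve} with $b'$ constant, and adjust the number of vertices as at the end of Section~\ref{sec:finite}. \qed

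\subsection{Proof of Corollary~\ref{cor:limit}}
Write $\Psi_\delta=\Psi((1+\delta)\EE X_H)$. Fix $\delta_1<\delta<\delta_2$ and a small $\eps>0$. Choose $k$ by Theorem~\ref{thm:main}(a), so that $\psi_k(H,n,p,\delta)\le(1+\eps)\Psi_{\delta_2}$. Let $\psi^*(n)$ be the relaxation of this problem in which the class sizes range over $\{1,\dots,B\}\cup[B,\infty)$, for a large constant $B$. Then $\psi^*\le\psi_k$. Rounding the sizes down multiplies the mass by at least $(1-1/B)^k$ and does not increase the cost or the load. So Proposition~\ref{prop:lower} gives $\Psi_{\delta_1}\le(1+\eps)\psi^*$ for large $n$.

As a function of a real variable $n$, the ratio $\psi^*(n)/\varphi(n)$ is definable in the real exponential field, which is o-minimal \cite{Wil}. It is therefore eventually monotone, and has a limit in $[0,\infty]$. Letting $\eps\to0$, we obtain
\[
\limsup_n\Psi_{\delta_1}/\varphi\le\liminf_n\Psi_{\delta_2}/\varphi\qquad\text{for all }\delta_1<\delta_2.
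\]
Thus the upper and lower limits agree at every continuity point of the nondecreasing function $\delta\mapsto\limsup_n\Psi_\delta/\varphi$. \qed

\subsection{Remaining questions}
Our bound on the number of classes uses a bounded number of halving rounds, and this is why (a) needs a polynomial gap above the threshold. We expect (a) to hold in the range of (b). Closer to the threshold, the schemes would have to be extended to allow tilting of whole copies of the densest subgraphs of $H$. We also do not know whether $k$ can be chosen independently of $\eps$.

\end{document}
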